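# Shortest geodesics of random plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero set of a Gaussian polynomial of large degree $d$ in the complex projective plane. For the induced metric, its shortest non-contractible loops have length of order $1/d$, and the rescaled lengths converge to a Poisson process. The $k$-th of them has limiting density proportional to $x^{4k-1}e^{-\mathcal Jx^4/4}$, with $\mathcal J$ explicit. For the hyperbolic metric, the systole is $2\pi^2/(\log d+G_d)$, where $G_d$ converges to a Gumbel variable. We also obtain limit laws for the injectivity radius and the extreme curvature of random hypersurfaces in every dimension. The proofs carry the method used for the smallest gaps of Coulomb gases over to the almost singular points of the hypersurface.

## 1. Introduction

Let $n\ge2$, and let $Z_d\subset\mathbb{CP}^n$ be the zero set of

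$$P(X)=\sum_{|\alpha|=d}\xi_\alpha\sqrt{\frac{d!}{\alpha!}}\,X^\alpha,\qquad X\in\mathbb C^{n+1},\tag{1.1}$$

where the $\xi_\alpha$ are independent standard complex Gaussians. The covariance kernel of $P$ is $\langle X,Y\rangle^d$, so its law is unitarily invariant. We give $Z_d$ the metric induced by the Fubini–Study metric, normalized so that lines have area $\pi$. Almost surely $Z_d$ is smooth and connected. For $n=2$ it has genus $(d-1)(d-2)/2$, so for $d\ge4$ it also carries a hyperbolic metric. Thus (1.1) is an algebraic model of a random surface of large genus.

A basic question about any such model is the length of its shortest non-contractible loop, the *systole*. For Weil–Petersson random surfaces, Mirzakhani and Petri [MP] answered it by proving that the length spectrum has a Poisson limit. For plane curves, Gayet [G] showed that the systole is $O(d^{-1/2})$ with probability bounded away from zero. Ancona and Gayet [AG] proved that, with high probability, the curvature of $Z_d$ is bounded by a power of $d$ and its injectivity radius is at least $d^{-(3n+2)/2-o(1)}$. For curves this gives a systole of at least $d^{-4-o(1)}$. To our knowledge, the true exponents were unknown, as was the size of the hyperbolic systole. We determine them, together with the limit laws.

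Our starting point is Charlier's work [C] on the smallest gaps of the two-dimensional Coulomb gas, which builds on [So, BB, SJ]. There, close pairs are thinned to remove clusters. Their factorial moments are then computed from the expansion of a kernel near the diagonal and its decay away from it. Almost double roots in one variable were treated in a similar spirit in [FY, MY]. On a curve, the role of a close pair is played by an almost singular point, near which the curve forms a thin neck.

Let $n=2$, and let $\Gamma$ be the set of nontrivial primitive free homotopy classes of unoriented loops in $Z_d$. We write $\ell(\gamma)$ and $\ell^{\rm hyp}(\gamma)$ for the minimal length in $\gamma\in\Gamma$ for the induced and hyperbolic metrics. Set

$$\mathcal E(r)=\int_0^{\pi/2}\sqrt{\cos^2\theta+r\sin^2\theta}\,d\theta,\qquad \mathcal J=\frac{15}{2}\int_0^1\frac{r^5(1-r^2)}{(1+r^2)^6\,\mathcal E(r)^4}\,dr .$$

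**Theorem 1.1.** *As $d\to\infty$, the point process $\sum_{\gamma\in\Gamma}\delta_{d\,\ell(\gamma)}$ converges in law to the Poisson process on $[0,\infty)$ with intensity $\mathcal Jx^3\,dx$.*

**Corollary 1.2.** *Fix $k\ge1$, and let $\ell_k$ be the $k$-th smallest of the lengths $\ell(\gamma)$. Then $d\,\ell_k$ converges in law to a variable with density*

$$\frac{\mathcal J^k}{(k-1)!\,4^{k-1}}\,x^{4k-1}e^{-\mathcal Jx^4/4},\qquad x>0.$$

*With probability tending to one, the $k$ shortest classes are represented by disjoint simple loops that are independent in homology.*

The remaining constants involve the Gaussian entire function

$$F(z)=\sum_{|\alpha|\ge2}\xi_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad z\in\mathbb C^n,\tag{1.2}$$

and its Hessian $H$ at $0$. For $n=2$, call a holomorphic map $k$ from the unit disc $\mathbb D$ to $\{F=0\}$ *admissible* if $k^{-1}(0)=\{0\}$. Define

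$$\omega(F)=\sup\{|k_1'(0)^THk_2'(0)|:\ k_1,k_2\text{ admissible}\},\qquad \kappa=\tfrac12\,\mathbb E\big[|\det H|^2\omega(F)^2\big].$$

(The sets $\{\omega>x\}$ are projections of Borel sets, hence universally measurable.)

**Theorem 1.3.** *We have $0<\kappa<\infty$. As $d\to\infty$, the points*

$$\frac{2\pi^2}{\ell^{\rm hyp}(\gamma)}-\log d,\qquad\gamma\in\Gamma,$$

*converge in law, on every half-line $(x,\infty)$, to the Poisson process with intensity $2\kappa e^{-2y}dy$. In particular the hyperbolic systole equals $2\pi^2/(\log d+G_d)$, where $\mathbb P(G_d\le x)\to\exp(-\kappa e^{-2x})$.*

Hence random plane curves, unlike Weil–Petersson random surfaces, lie outside any fixed thick part of moduli space with probability tending to one. We do not have a closed form for $\kappa$.

For general $n$, let $a$ and $b$ be the largest and smallest singular values of $H$. Let $\iota(H)$ be the injectivity radius of the quadric $Q_H=\{z^THz=2\}\subset\mathbb C^n$.

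**Theorem 1.4.** *Let $n\ge2$, and let $K_{\min}$ be the minimal holomorphic sectional curvature of $Z_d$. For every $x>0$,*

$$\mathbb P\big(d^{\frac{n+2}4}\operatorname{inj}(Z_d)>x\big)\to e^{-\mathcal A_nx^4},\qquad \mathbb P\big(K_{\min}>-x\,d^{\frac{n+2}2}\big)\to e^{-\mathcal B_n/x^2},$$

*where $\mathcal A_n=\frac1{n!}\mathbb E[|\det H|^2\iota(H)^{-4}]$ and $\mathcal B_n=\frac1{n!}\mathbb E[|\det H|^2a^4b^{-2}]$ are positive and finite. For curves, $\mathcal A_2=4\mathcal J$ and $\mathcal B_2=147$.*

**Outline.** Section 2 shows that short loops and large curvature occur only near almost singular points, and describes $Z_d$ there. In Section 3 we adapt the scheme of [C, Section 3] to prove that these points are asymptotically Poisson, and we deduce the main results. The hyperbolic metric depends on the whole curve and needs a further result, Theorem 2.4, which is proved in Appendix A.

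## 2. Estimates near almost singular points

We set $L=\log d$ and $\varepsilon=10^{-3}$, and take $d$ large. The constants $c,C>0$ do not depend on $d$. From now on distances in $\mathbb{CP}^n$ are multiplied by $\sqrt d$, so that the total volume is $(\pi d)^n/n!$. The symbols $\ell$, $\operatorname{inj}$ and $K_{\min}$ keep their original normalization.

For $u\in U(n+1)$, let $f_u(z)=P(u(1,z/\sqrt d))$. Then $z\in\mathbb C^n$ is a chart centered at $[u(1,0)]$. In it the metric is $(1+O(|z|^2/d))|dz|^2$, and is at most $|dz|^2$. In law,

$$f_u(z)=\sum_{|\alpha|\le d}\xi_\alpha\,c_{d,|\alpha|}\frac{z^\alpha}{\sqrt{\alpha!}},\qquad c_{d,j}^2=\prod_{0\le i<j}\Big(1-\frac id\Big).\tag{2.1}$$

For $|w|\le1$, composing $u$ with a plane rotation gives a chart $u'$ centered at the point $w$, and

$$f_{u'}(z)=\Big(1+\frac{|w|^2}d\Big)^{-d/2}\Big(1-\frac{\langle z,w\rangle}d\Big)^{d}f_u(\Psi(z)).\tag{2.2}$$

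Here $\Psi$ is holomorphic, $\Psi(0)=w$, and $\Psi(z)=w+z+O(|w|/d)$ for $|z|\le2$.

Choose measurably a chart centered at each point $p$, and call the resulting function $f_p$. Let $H_p$ be its Hessian at $0$, with singular values $a=a_1\ge\dots\ge a_n=b$, and put

$$F_p=f_p-f_p(0),\qquad t=|f_p(0)|,\qquad \tau=d^{n/2}t,\qquad g=|\nabla f_p(0)|.$$

For fixed $p$, the variables $t,g,F_p$ are independent, and $H_p$ has the law of $\sqrt{1-1/d}\,H$. By Takagi's factorization, a unitary change of coordinates turns $z^THz$ into $\sum a_iz_i^2$. The singular values of $H$ have density proportional to $\prod a_i\prod_{i<j}(a_i^2-a_j^2)\,e^{-\sum a_i^2/2}$, so $\mathbb P(b\le s)\le Cs^2$. For $n=2$ the density is

$$ab(a^2-b^2)e^{-(a^2+b^2)/2},\qquad a>b>0.\tag{2.3}$$

We call $q$ *critical* if $g(q)=0$. In any chart, the critical points are the zeros of

$$\Phi(z)=\nabla f(z)-\frac{\bar z\,f(z)}{1+|z|^2/d}.$$

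At a critical center, the differential of $\Phi$ is $v\mapsto H_qv-f_q(0)\bar v$. Its real Jacobian has modulus $J=\prod_i|a_i^2-t^2|$.

We use the Kac–Rice formula; see [AW, Chapter 6], and [DSZ] for these critical points. For measurable $\psi(q_1,\dots,q_k;P)\ge0$ and $d>2k$,

$$\mathbb E\sum_{\substack{q_1,\dots,q_k\\ \text{distinct, critical}}}\psi=\int_{(\mathbb{CP}^n)^k}\int_{\mathbb C^k}D_{\mathbf p}(\mathbf v)\,\mathbb E\Big[\psi\prod_iJ(p_i)\,\Big|\,f_{p_i}(0)=v_i,\ \nabla f_{p_i}(0)=0\ \ \forall i\Big]d\mathbf v\,d\mathbf p.\tag{2.4}$$

Here $D_{\mathbf p}(\mathbf v)$ is the density of the vector $(f_{p_i}(0),\nabla f_{p_i}(0))_i$ at $(v_i,0)_i$. This vector is nondegenerate for distinct $p_i$, as the proof of Lemma 3.3 shows. For $k=1$ and unitarily invariant $\psi$, the formula reads

$$\mathbb E\sum_{q\text{ critical}}\psi=\frac2{n!}\int_0^\infty\mathbb E_\tau[J\psi]\,e^{-\tau^2/d^n}\,\tau\,d\tau,\tag{2.5}$$

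where $\mathbb P_\tau$ is the law of $P$ given $\nabla f_q(0)=0$ and $f_q(0)=\tau d^{-n/2}$ at a fixed $q$.

A *neck point* is a critical point with $\tau\le d^{15\varepsilon}$ and $b\ge d^{-6\varepsilon}$.

**Lemma 2.1.** *With probability tending to one, $Z_d$ is smooth and the following hold.*

1. *$|f_u(z)|\le L$ for all $u$ and all $|z|\le4$.*
2. *Every $p\in Z_d$ with $g(p)\le\eta:=d^{-n/4+2\varepsilon}$ lies within distance $d^{-n/4+8\varepsilon}$ of a neck point.*
3. *Every critical point has $\tau\ge d^{-\varepsilon}$.*

We denote this event by $\mathcal G$.

*Proof.* By (2.1), $\sup_{|z|\le10}|f_u|$ has Gaussian tails, uniformly in $d$. Covering $\mathbb{CP}^n$ by $O(d^n)$ unit balls, we get $|P|\le e^{-8}L$ on the unit sphere with probability tending to one. This implies (1). By (2.5), the mean number of points violating (3) is $O(d^{-2\varepsilon})$.

Assume (1), and let $p\in Z_d$ satisfy $g(p)\le\eta$. If $p'$ has coordinate $w$ in the chart at $p$, with $|w|\le r$ and $r\in[\eta,1]$, then (2.2) and Cauchy's estimates give

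$$t(p')\le CLr^2,\qquad g(p')\le CLr,\qquad |b(p')-b(p)|\le CLr.\tag{2.6}$$

Put $\beta=d^{-5\varepsilon}$. If $b(p)\le\beta$, the set $\{t\le CL\eta^2,\ g\le CL\eta,\ b\le2\beta\}$ therefore has volume at least $c\eta^{2n}$. Its mean volume is at most $Cd^n(L\eta^2)^2(L\eta)^{2n}\beta^2$. By Markov's inequality, such a $p$ exists with probability $O(L^{2n+2}d^{-2\varepsilon})$.

We may thus assume $b(p)>\beta$. On the ball of radius $r=2\eta/\beta$ we have $D\Phi=H_p+O(Lr)$, and $Lr=o(\beta)$. So $z\mapsto z-H_p^{-1}\Phi(z)$ is a contraction of this ball. Its fixed point is critical, and is a neck point by (2.6). ∎

The norm of the second fundamental form of $Z_d$ at $p$ is

$$|\mathrm{II}|=g^{-1}\max\{|v^TH_pv|:\ |v|=1,\ \nabla f_p(0)\cdot v=0\},$$

and the Gauss equation gives

$$K_{\min}=4-2d\max_{Z_d}|\mathrm{II}|^2.\tag{2.7}$$

In the next two lemmas the errors are uniform over $\mathcal G$ and over the neck points.

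**Lemma 2.2.** *On $\mathcal G$, let $q$ be a neck point, and let $U_q=\{|z|\le d^{-1/10}\}$ in its chart. Then $U_q$ contains no other critical point. There is an injective holomorphic map $\phi$ on $U_q$ with*

$$\phi(0)=0,\qquad D\phi=I+o(1),\qquad F_q=\tfrac12\phi^TH_q\phi.$$

*Moreover, $\max_{Z_d\cap U_q}|\mathrm{II}|^2=(1+o(1))\,a^2/(2bt)$.*

*Proof.* The first claim follows from

$$|\Phi(z)|\ge b|z|-t|z|-CL|z|^2.\tag{2.8}$$

By Taylor's formula, $F_q(z)=\frac12z^TH(z)z$, where $H(z)=H_q+O(L|z|)$ is symmetric and holomorphic. For $|z|\le cb/L$, define $S(z)=(H_q^{-1}H(z))^{1/2}$ by its power series at the identity. Then $H_qS$ is symmetric, so $S^TH_qS=H(z)$. Take $\phi(z)=S(z)z$. On $U_q$ we have $D\phi=I+O(L|z|/b)$ and $D^2\phi=O(L/b)$.

The map $\phi$ sends $Z_d$ into a quadric, which in suitable unitary coordinates is $\sum a_i\phi_i^2=2t$. By the chain rule and (2.2), $|\mathrm{II}|$ equals $1+o(1)$ times the corresponding quantity for the quadric, plus $O(L/b)$. On the quadric, the squared gradient is $\sum a_i^2|\phi_i|^2\ge2bt$. Its second fundamental form therefore has norm at most $a/\sqrt{2bt}$, with equality at $(0,\dots,0,\sqrt{2t/b})\in\phi(U_q)$. Finally, $L/b=o(a/\sqrt{bt})$. ∎

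Now let $n=2$. In the coordinates just used, set $y_{1,2}=(\sqrt a\,\phi_1\pm i\sqrt b\,\phi_2)/\sqrt2$. After multiplying $y_1$ by a unimodular constant, we have $F_q=y_1y_2$. With $r=d^{-1/5}$, the bidisc $B_q=\{|y_1|,|y_2|\le r\}$ satisfies

$$\{|z|\le d^{-1/4}\}\subset B_q\subset\{|z|\le d^{-1/6}\}.$$

In particular these bidiscs are disjoint. The *neck* at $q$ is the annulus

$$Z_d\cap B_q=\{y_1y_2=-f_q(0),\ t/r\le|y_1|\le r\}.$$

Let $\gamma_q$ be the class of its core, and put $\lambda_q=4\sqrt{2t/b}\;\mathcal E(b/a)$.

**Lemma 2.3.** *Let $n=2$. On $\mathcal G$ the following hold.*

1. *The cores of any $m\le d-2$ necks are independent in homology. The $\gamma_q$ are distinct elements of $\Gamma$.*
2. *The minimal length of a non-contractible loop inside the neck at $q$ is $(1+o(1))\lambda_q$, and $\gamma_q$ contains a loop of length $(1+o(1))\lambda_q$.*
3. *Every non-contractible loop in $Z_d$ of length at most $d^{-1/2+\varepsilon}$ lies in a neck.*

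*Proof.* (1) It suffices to show that removing the $m$ open necks leaves $Z_d$ connected. Suppose instead that what remains splits into two nonempty parts $\Sigma$ and $\Sigma'$. In each $B_q$, cap the two boundary circles with the discs

$$\{y_2=-f_q(0)\bar y_1/r^2\},\qquad\{y_1=-f_q(0)\bar y_2/r^2\}.$$

Since $t<r^2$, these discs meet only at $0$, transversally and positively.

The capped surfaces have integer degrees $k$ and $d-k$, because their sum differs from $Z_d$ by cycles in the contractible sets $B_q$. Their intersection number $k(d-k)$ is the number of necks joining $\Sigma$ to $\Sigma'$. As $Z_d$ is connected, this number lies in $[1,d-2]$. No integer $k$ allows this.

(2) Parametrize the conic by $(A\cos\theta,B\sin\theta)$, where $A^2=2t/a$, $B^2=2t/b$ and $\theta=s+i\sigma\in\mathbb C/2\pi\mathbb Z$. Its metric is

$$\big(A^2\sin^2s+B^2\cos^2s+(A^2+B^2)\sinh^2\sigma\big)(ds^2+d\sigma^2).$$

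So the ellipse $\sigma=0$, which has length $\lambda_q$ and lies in $\phi(B_q)$, is a shortest non-contractible loop. The map $\phi$ changes lengths by a factor $1+o(1)$.

(3) Let $p$ be a point of the loop. If $g(p)>\eta$, then $\nabla f_p(z)=\nabla f_p(0)+o(g)$ for $|z|\le10d^{-1/2+\varepsilon}$. The loop then lies in a part of $Z_d$ that is a graph over a disc, so it is contractible. Hence $g(p)\le\eta$, and Lemma 2.1(2) places the loop in some $B_q$. ∎

For $\gamma\in\Gamma$, put $T(\gamma)=2\pi^2/\ell^{\rm hyp}(\gamma)$. In a fixed degenerating family, the asymptotics $T\sim\log(1/t)$ are classical; see Wolpert [W]. We need the next term, in a setting where the genus diverges.

**Theorem 2.4 (Hyperbolic length of a neck).** *Let $n=2$. There are an event $\mathcal G'\subset\mathcal G$ with $\mathbb P(\mathcal G')\to1$ and a function $R(q)=R(q;P)\ge1$, both unitarily invariant, with the following properties.*

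(a) *For every $m$, we have $\mathbb P_\tau(\mathcal G',\,R(q)>s)\le C_ms^{-m}$ for all $s\ge1$ and $\tau\le d$.*

(b) *Fix $x\in\mathbb R$. For large $d$, on $\mathcal G'$, every $\gamma\in\Gamma$ with $T(\gamma)\ge L-x$ equals $\gamma_q$ for a neck point $q$, and $te^{T(\gamma)}\le CbR(q)^2$.*

(c) *Consider a deterministic sequence of polynomials in $\mathcal G'$ with $d\to\infty$, and neck points $q=q_d$ with $\tau$ and $R(q)$ bounded. Suppose that $F_q\to F$ locally uniformly, where $\det H\ne0$ and $0$ is the only singular point of $\{F=0\}$. Then $te^{T(\gamma_q)}\to\omega(F)$.*

## 3. Proofs of main results

Let $\mathcal O$ be the space of entire functions on $\mathbb C^n$, with locally uniform convergence. On $\mathbb{CP}^n\times[0,\infty)\times\mathcal O$ consider the measure

$$\Lambda=\frac2{n!}\,\nu(dq)\ \tau\,d\tau\ |\det H|^2\,\mathbb P(dF),$$

where $\nu$ is the uniform probability measure and $\mathbb P(dF)$ is the law of (1.2).

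**Proposition 3.1.** *Fix $M>0$. The points $(q,\tau(q),F_q)$, for $q$ critical with $\tau(q)\le M$, converge in law to the Poisson process with intensity $\Lambda|_{\{\tau\le M\}}$.*

We first thin the process. Call a critical point *retained* if $\tau\le M$, $b\ge1/L$, and $|F_q|\le L$ on the unit ball.

**Lemma 3.2.** *With probability tending to one, all critical points with $\tau\le M$ are retained. Distinct retained points are always at distance at least $L^{-3}$.*

*Proof.* Under $\mathbb P_\tau$, the function $F_q$ has its unconditioned law, which converges to that of $F$, and $J$ has bounded moments. By (2.5), the mean number of discarded points tends to zero. At a retained point, (2.8) holds for $|z|\le1/2$, and its right side is positive for $0<|z|\le2L^{-3}$. ∎

The next lemma controls nearby points. It replaces the Hadamard–Fischer inequality used in [C].

**Lemma 3.3.** *If $p_1,\dots,p_k$ have mutual distances at least $\delta\in(0,1]$, then $D_{\mathbf p}\le C_k\delta^{-C_k}$.*

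*Proof.* Work in the chart at $p_1$. Those other points that are not at infinity have coordinates $w_j$ with $|w_j|\ge\delta$. Consider

$$l(z)\prod_j\Big(1-\frac{\langle z,w_j\rangle}{|w_j|^2}\Big)^2,$$

where the affine function $l$ is chosen to produce a given $1$-jet of norm one at $0$. This polynomial has degree less than $2k$ and coefficients $O(\delta^{-2k})$. Its homogenization to degree $d>2k$ has zero $1$-jet at $p_2,\dots,p_k$, including those at infinity. By (2.1), the corresponding vector $(\xi_\alpha)$ has norm $O(\delta^{-2k})$.

Repeating this at each $p_i$, we see that the map from $(\xi_\alpha)$ to the $k$ jets has a right inverse of norm $O(\delta^{-2k})$. The covariance matrix of the jets is thus at least $c_k\delta^{4k}I$. ∎

**Lemma 3.4.** *For every $k\ge1$ and every continuous $\chi$ with values in $[0,1]$,*

$$\mathbb E\sum_{\substack{q_1,\dots,q_k\\ \text{distinct, retained}}}\ \prod_{i=1}^k\chi(q_i,\tau(q_i),F_{q_i})\longrightarrow\Big(\int_{\tau\le M}\chi\,d\Lambda\Big)^k.$$

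*Proof.* Apply (2.4) and write $v_i=d^{-n/2}\tau_ie^{i\theta_i}$. Then $dv_i\,dp_i$ becomes $\frac{\pi^n}{n!}\tau_i\,d\tau_i\,d\theta_i\,\nu(dp_i)$, which does not depend on $d$. By Lemma 3.2, only tuples with mutual distances at least $L^{-3}$ contribute.

*Tuples with two points within distance $L$.* These have $\nu^{\otimes k}$-measure $O(L^{2n}d^{-n})$. At retained points $J\le CL^{2n}$, and Lemma 3.3 gives $D_{\mathbf p}\le L^{C_k}$. Their contribution tends to zero.

*Tuples with all distances at least $L$.* The kernel is $\langle X,Y\rangle^d$, and $\cos\theta\le e^{-\theta^2/2}$ on $[0,\pi/2]$. Hence, for fixed $r$,

$$\big|\mathbb E f_{p_i}(z)\overline{f_{p_j}(w)}\big|\le e^{r^2-(L-2r)^2/2},\qquad i\ne j,\quad|z|,|w|\le r.$$

So the covariance of the jets is $I+o(1)$ and $D_{\mathbf p}\to\pi^{-k(n+1)}$, uniformly on this region. By Gaussian regression, the conditional means of the $F_{p_i}$ tend to zero. Their conditional covariances converge locally uniformly to those of $k$ independent copies of $F$.

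It follows that the conditioned functions converge in law to these copies, and that the $J(p_i)$ have uniformly bounded moments. The conditional probability of retention tends to one. The integrand is therefore bounded on this region, and for fixed distinct $p_i$ it converges to

$$\prod_i\pi^{-n-1}\,\mathbb E\big[|\det H|^2\chi(p_i,\tau_i,F)\big].$$

Dominated convergence completes the proof. ∎

*Proof of Proposition 3.1.* By Bonferroni's inequalities and Lemma 3.4, the mean of $\prod_q(1-\chi)$ over retained points tends to $\exp(-\int_{\tau\le M}\chi\,d\Lambda)$. Thus the Laplace functionals converge, which gives convergence in law [K, Theorem 4.11]. Lemma 3.2 removes the thinning. ∎

We record three consequences. First, with probability tending to one, all critical points with $\tau\le M$ are neck points. Second, by Skorokhod's theorem, we may couple the polynomials so that these finitely many marked points converge almost surely. Third, $J\le|\det H_q|^2$ at neck points. So for fixed $x$, formula (2.5) gives

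$$\sup_d\ \mathbb E\,\#\{\text{neck points}:\ M<\tau\le xa^2/b\}\le Cx^2\,\mathbb E\big[|\det H|^2a^4b^{-2};\ xa^2/b>M\big]\xrightarrow[M\to\infty]{}0,\tag{3.1}$$

where we used $|\det H|^2a^4b^{-2}\le a^{2n+2}$.

*Proof of Theorem 1.1 and Corollary 1.2.* By Lemma 2.3, on $\mathcal G$, every $\gamma\in\Gamma$ with $d\,\ell(\gamma)\le x$ equals $\gamma_q$ for a unique neck point $q$, and

$$d\,\ell(\gamma_q)=(1+o(1))\,Y,\qquad Y=4\sqrt{2\tau/b}\;\mathcal E(b/a).$$

Conversely, each neck point with bounded $Y$ yields such a class. The inequality $Y\le2x$ implies $\tau\le x^2a^2/b$. So (3.1) and Proposition 3.1 show that the limit is the Poisson process whose intensity is the image of $\Lambda$ under $Y$. By (2.3), with $b=ra$,

$$\Lambda(Y\le x)=\frac{x^4}{2048}\,\mathbb E\frac{a^2b^4}{\mathcal E(b/a)^4}=\frac{x^4}{2048}\int_0^1\frac{r^5(1-r^2)}{\mathcal E(r)^4}\int_0^\infty a^{11}e^{-a^2(1+r^2)/2}\,da\,dr.$$

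The inner integral is $3840(1+r^2)^{-6}$, so $\Lambda(Y\le x)=\mathcal Jx^4/4$.

The density in the corollary is that of the $k$-th point of this process. Its last assertion follows from Lemma 2.3(1). ∎

*Proof of Theorem 1.3.* Fix $x$. By Theorem 2.4(b), on $\mathcal G'$, each class with $T\ge L-x$ comes from a neck point with $\tau\le Ce^xaR^2$. Under $\mathbb P_\tau$, the variables $a$ and $R\mathbf 1_{\mathcal G'}$ have bounded moments of all orders. By (2.5), for every $M\ge0$,

$$\mathbb E\big[\mathbf 1_{\mathcal G'}\,\#\{\text{neck points}:\ \tau>M,\ T(\gamma_q)\ge L-x\}\big]\le\frac{C_x}{1+M}.\tag{3.2}$$

In the same way, the maximum of $R(q)$ over critical points with $\tau\le M$ is tight.

The function $F$ almost surely satisfies the hypotheses of Theorem 2.4(c). Indeed, on $\{z_i\neq0\}$, the function $F/z_i^2$ is a Gaussian constant plus an independent holomorphic function. By Sard's theorem, $0$ is almost surely a regular value of it.

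Under the coupling above, Theorem 2.4(c) and the tightness of $R$ now give

$$T(\gamma_q)-L\to\log(\omega(F)/\tau)$$

in probability, for each point with $\tau\le M$. Fatou's lemma and (3.2), taken with $x=0$ and cutoff $0$, show that $\mathbb E[|\det H|^2\min(\omega,M)^2]\le C$ for all $M$. Hence $\kappa<\infty$. Small discs in the two branches of $\{F=0\}$ show that $\omega>0$, so $\kappa>0$.

Finally, (3.2) lets us send $M\to\infty$, and $\Lambda(\log(\omega/\tau)>y)=\kappa e^{-2y}$. ∎

*Proof of Theorem 1.4.* On $\mathcal G$, a point of $Z_d$ with $|\mathrm{II}|\ge cd^{n/4}$ has $g\le CLd^{-n/4}\le\eta$, so it lies in some $U_q$. By Lemma 2.2, (2.7) and (3.1), the variable $-d^{-(n+2)/2}K_{\min}$ converges in law to the maximum of $a^2/(b\tau)$ over the Poisson process. Since $\Lambda(a^2/(b\tau)>x)=\mathcal B_n/x^2$, the second limit follows.

For the first limit, let $s=\sqrt d\,\operatorname{inj}(Z_d)$ and use the coupling. At each point with $\tau\le M$, dilate the chart by $t^{-1/2}$. Up to a rotation, $Z_d$ then converges smoothly on compact sets to $Q_H$. For every $s'>\iota(H)$, some geodesic of $Q_H$ of length $s'$ is not minimizing, and this property passes to the approximating geodesics. Therefore

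$$\limsup d^{n/4}s\le m_M:=\min_{\tau\le M}\sqrt\tau\,\iota(H).$$

Conversely, suppose that $d^{n/4}s\le x$. By Klingenberg's lemma, $Z_d$ has either a closed geodesic of length $2s$, or a geodesic of length $s$ with conjugate endpoints. This geodesic contains a point where $|\mathrm{II}|\ge c/s$. In the first case this follows from Fenchel's theorem in a chart, and in the second from the Gauss equation and Rauch's comparison theorem.

That point lies in $U_q$ for a neck point with $a^2/(bt)\ge c/s^2$, and hence $\tau\le Cx^2a^2/b$. By (3.1), we have $\tau\le M$ outside an event whose probability tends to zero as $M\to\infty$.

Now let constants depend on $x$ and on the limiting marks. Then $s$ is comparable to $\sqrt t$, and $|\mathrm{II}|\le C/|z|$ on $Z_d\cap U_q$. So the dilated geodesic stays in a compact set. Along subsequences it converges to a nonconstant geodesic of $Q_H$ that is closed or has conjugate endpoints. Thus $d^{n/4}s\ge m_M-o(1)$. Since $\Lambda(\sqrt\tau\,\iota(H)\le x)=\mathcal A_nx^4$, letting $M\to\infty$ proves the first limit.

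It remains to check the constants. We saw after (3.1) that $\mathcal B_n<\infty$. The same comparison arguments, applied to geodesic loops and conjugate points of $Q_H$, give $\iota(H)\ge c\sqrt b/a$. Hence $\mathcal A_n\le C\mathcal B_n$. Also $\iota(H)<\infty$ because $Q_H$ is not contractible, so $\mathcal A_n>0$.

For $n=2$, the conic has nonpositive curvature, so $\iota(H)$ is half the length of its ellipse. This gives $\mathcal A_2=4\mathcal J$. By (2.3), $a^2/2$ is the sum of an exponential variable of mean $1/2$ and an independent Gamma$(2,1)$ variable. Hence $\mathcal B_2=\frac12\mathbb Ea^6=147$. ∎

## Appendix A. Proof of Theorem 2.4

Here $n=2$. For $p\in Z_d$, let $\varrho(p)=|h'(0)|$, where $h:\mathbb D\to Z_d$ is a universal covering with $h(0)=p$. By the Schwarz lemma, every holomorphic map $h$ from a disc of center $w$ and radius $s$ into $Z_d$ satisfies

$$|h'(w)|\le\varrho(h(w))/s.\tag{A.1}$$

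With $\operatorname{dist}$ denoting the distance in $\mathbb{CP}^2$, define

$$R(q)=\max\Big\{1,\ \max_{p\in Z_d}\big(\varrho(p)-\operatorname{dist}(p,q)\big)\Big\}.$$

**Step 1: proof of (a).** We show that a large value of $\varrho$ forces $Z_d$ to nearly contain a piece of a line. This is a form of Brody's reparametrization [Br]. Mohsen [Mo] used a related argument for Donaldson-type hypersurfaces.

Call $p\in Z_d$ *$s$-flat* if there is a holomorphic map $h:\{|\zeta|<s/2\}\to Z_d$ with $h(0)=p$, $|h'(0)|=1$ and $|h'|\le4$.

Suppose $R(q)>1$. Let $p_0$ attain the maximum in its definition, and put $S=\varrho(p_0)=R(q)+\operatorname{dist}(p_0,q)$. Then $\varrho(p)\le S+\operatorname{dist}(p,p_0)$ for all $p$. For the universal covering $h$ at $p_0$, (A.1) and Gronwall's inequality give

$$S+\operatorname{dist}(h(\zeta),p_0)\le\frac S{1-|\zeta|}.$$

Hence $|h'|\le4S$ for $|\zeta|\le1/2$. Rescaling $\zeta$, we obtain:

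$$\text{if }R(q)>1,\text{ then for some }S\ge R(q)\text{ there is an }S\text{-flat point within distance }S\text{ of }q.\tag{A.2}$$

We claim that, for every $m$ and $1\le s\le d^{1/4}$, a given ball of radius $1/2$ contains an $s$-flat point with probability at most $C_ms^{-m}$. The claim holds under $\mathbb P$, and under $\mathbb P_\tau$ for $\tau\le d$. We may assume that $s$ is large.

Let $f$ be the polynomial in the chart at the center of the ball, and let $W=\sup_{|z|\le10}|f|$. Under $\mathbb P_\tau$, the vector $(\xi_\alpha)$ is a standard Gaussian on a subspace of codimension $3$, shifted by a vector of norm at most one. So $W$ has bounded moments of all orders under either law, and we may assume $W\le\sqrt s$.

If the ball contains an $s$-flat point, Cauchy's estimates give $h(\zeta)=z_0+\zeta v+O(1/s)$ for $|\zeta|\le1$. Here $|z_0|\le1$ and $\frac12\le|v|\le2$, and we may take $(z_0,v)$ in a fixed net with $O(s^8)$ elements. Since $f\circ h=0$, the first $k$ Taylor coefficients of $\zeta\mapsto f(z_0+\zeta v)$ are $O(s^{-1/2})$.

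The linear map from $(\xi_\alpha)$ to these coefficients has a right inverse of norm at most $C_k$, given by polynomials in $\langle z-z_0,v\rangle$. On a subspace of codimension $3$, it still has $k-3$ singular values at least $1/C_k$. The probability is therefore at most $C_ks^8s^{-(k-3)}$. Taking $k$ large proves the claim.

Let $\mathcal G'$ be the part of $\mathcal G$ on which there is no $d^{\varepsilon/2}$-flat point. A union bound over $O(d^2)$ balls gives $\mathbb P(\mathcal G')\to1$. By (A.2), on $\mathcal G'$,

$$\varrho\le d^{\varepsilon/2},\qquad R\le d^{\varepsilon/2}.\tag{A.3}$$

If $R(q)>s$ on $\mathcal G'$, then for some $j\ge0$ with $2^js\le d^{\varepsilon/2}$ there is a $2^js$-flat point within distance $2^{j+1}s$ of $q$. Cover this region by $O((2^js)^4)$ balls and sum over $j$. This proves (a).

**Step 2: proof of (b).** The annular cover associated with $\gamma$ is the cylinder $\{w\in\mathbb C/2\pi i\mathbb Z:\ |\operatorname{Re}w|<T/2\}$. Let $h$ be the covering map, and put

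$$T'=\min(T,2L),\qquad \delta(w)=T'/2-|\operatorname{Re}w|.$$

If $\psi$ is holomorphic and bounded by $D$ on $\{\delta\ge1\}$, and $\psi_0$ is its mean over circles, its Laurent series gives

$$|\psi(w)-\psi_0|\le CDe^{-\delta(w)}\qquad\text{on }\{\delta\ge1\}.\tag{A.4}$$

By (A.1) and (A.3), $|h'|\le d^{\varepsilon/2}$ on $\{\delta\ge1\}$. The image of this set has diameter $O(Ld^{\varepsilon/2})$, so it lies in the almost Euclidean part of a chart. The function $h'$ has mean zero. By (A.4), the loop $h(\{\operatorname{Re}w=0\})$ has length at most

$$Cd^{\varepsilon/2}e^{-T'/2}\le d^{-1/2+\varepsilon}.$$

By Lemma 2.3 it lies in the neck at some $q$. As $\gamma$ is primitive, the loop winds once around this neck, and $\gamma=\gamma_q$.

Work in the chart at $q$, write $R=R(q)$, and let $D=\max_{\delta\ge1}|h|$. Fix a large constant $N$. By (A.4), $|h|\le1+CDe^{-N}$ on $\{\delta\ge N\}$. By (A.1), $|h'|\le(R+\operatorname{dist}(h,q))/\delta$. Integrating along horizontal segments gives

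$$R+\operatorname{dist}(h(w),q)\le\frac N{\delta(w)}\big(R+1+CDe^{-N}\big),\qquad0<\delta(w)\le N.$$

Thus $D\le2N(R+1+CDe^{-N})$, and for $N$ large this yields $D\le CR$. Consequently

$$|h|\le d^{-1/6}+CRe^{-\delta}\ \text{ on }\{\delta\ge1\},\qquad\operatorname{dist}(h,q)\le CR/\delta\ \text{ on }\{0<\delta\le1\}.\tag{A.5}$$

Now $|h'|\le CR$ on $\{\delta\ge1\}$, so the middle loop has length at most $CRe^{-T'/2}$. By Lemma 2.3(2), its length is at least $\sqrt{t/b}$. Hence $te^{T'}\le CbR^2$. Together with (A.3) and Lemma 2.1, this gives $e^{T'}\le CLd^{1+2\varepsilon}<d^2$. So $T'=T$, and (b) follows.

**Step 3: the lower bound in (c).** We may pass to subsequences freely. Since $F_q\to F$, the construction in Lemma 2.2 works on a fixed ball. It gives coordinates $y_1^d,y_2^d$ with $F_q=y^d_1y^d_2$, converging to coordinates with $F=y_1y_2$. Near $0$, an admissible map lies in one of the two axes. Therefore

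$$\omega(F)=\sup\rho_1\rho_2,\qquad\rho_i=|(y_i\circ k_i)'(0)|.$$

Fix admissible $k_1,k_2$ with $\rho_1\rho_2>0$. After an arbitrarily small dilation, they extend holomorphically beyond $\overline{\mathbb D}$ and vanish only at $0$. The two components of $\nabla F\circ k_i$ have no common zero on the punctured disc. So there is a holomorphic $V_i$ there with $(\nabla F\circ k_i)\cdot V_i=1$.

Fix a small $r>0$. By the implicit function theorem, the equation $f_q(k_i+s_iV_i)=0$ has a holomorphic solution $s_i(\zeta)$ on $\{r/2\le|\zeta|\le1\}$ that tends uniformly to zero. The maps $h_i=k_i+s_iV_i$ take values in $Z_d$ and converge to $k_i$.

For large $d$, the function $y_i^d\circ h_i$ is univalent near $|\zeta|=r$. On this circle its modulus is $\rho_ir(1+O(r)+o(1))$. The two curves $h_i(\{|\zeta|=r\})$ therefore bound an annulus in $Z_d$ with core $\gamma_q$ and modulus at least

$$\log(\rho_1\rho_2r^2/t)-O(r)-o(1).$$

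Here the modulus of $\{r_1<|\zeta|<r_2\}$ is $\log(r_2/r_1)$.

Glue a copy of $\{r\le|\zeta|<1\}$ to each boundary curve by means of $h_i$. The result is an annulus that maps holomorphically to $Z_d$, with its core sent to $\gamma_q$. By Grötzsch's inequality, its modulus is at least $\log(\rho_1\rho_2/t)-O(r)-o(1)$. By the Schwarz–Pick lemma, its modulus is at most $T(\gamma_q)$. Letting $d\to\infty$, then $r\to0$, and taking the supremum over $k_1,k_2$, we get

$$\liminf te^{T(\gamma_q)}\ge\omega(F)>0.$$

**Step 4: the upper bound in (c).** By Step 3, $T=T(\gamma_q)\ge L-x$ for some fixed $x$, so (A.5) applies. Regard the covering $h$ as a function of $\zeta=e^{w-T/2}$, where $e^{-T}<|\zeta|<1$. By (A.5) and Montel's theorem, we may assume that

$$h(\zeta)\to k_1(\zeta),\qquad h(e^{-T}/\zeta)\to k_2(\zeta)$$

locally uniformly on $\mathbb D\setminus\{0\}$. The limits take values in $\{F=0\}$, and by (A.5) they extend holomorphically with $k_i(0)=0$.

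Each $k_i$ is admissible or identically zero. Indeed, suppose $k_i(\zeta_0)=0$ with $\zeta_0\ne0$. The functions $y_1^d,y_2^d$ do not vanish on $Z_d$. By Hurwitz's theorem, both $y_1\circ k_i$ and $y_2\circ k_i$ then vanish near $\zeta_0$, so $k_i\equiv0$.

For small fixed $r$, (A.5) shows that $h$ maps $\{e^{-T}/(2r)\le|\zeta|\le2r\}$ into the coordinate ball. There $|y_1^d\circ h|\,|y_2^d\circ h|=t$. After exchanging the coordinates if necessary, $y_1^d\circ h$ has winding number $1$. The mean of $\log|y_1^d(h(\zeta))/\zeta|$ over circles is thus constant. Comparing the circles $|\zeta|=r$ and $|\zeta|=e^{-T}/r$ gives

$$\log(te^T)=\int_0^{2\pi}\log\frac{|y_1^d(h(re^{i\theta}))|}{r}\,\frac{d\theta}{2\pi}+\int_0^{2\pi}\log\frac{|y_2^d(h(e^{-T-i\theta}/r))|}{r}\,\frac{d\theta}{2\pi}.$$

The left side is bounded below by Step 3, and each integral is bounded above. So neither $y_1\circ k_1$ nor $y_2\circ k_2$ vanishes identically, and both $k_i$ are admissible. By Hurwitz's theorem and the winding number, the only zero of $y_i\circ k_i$ in $|\zeta|\le r$ is a simple zero at $0$. The right side therefore converges to

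$$\log\big|(y_1\circ k_1)'(0)\,(y_2\circ k_2)'(0)\big|\le\log\omega(F).$$

This proves (c). ∎
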